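\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\sZ}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\Cell}{\mathsf{C}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Var}{Var}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}
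\title{Continuous differentiability of the time constant\\ for supercritical Bernoulli percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent\textbf{Abstract}: In supercritical bond percolation on $\sZ^d$, $d\ge2$, the chemical distance between $0$ and $ne_1$ is asymptotic to $n\mu_p(e_1)$. The map $p\mapsto\mu_p(e_1)$ is known to be locally Lipschitz. We prove that it is continuously differentiable between the percolation threshold and the oriented percolation threshold. The main step is a law of large numbers for all local observables along a long geodesic. No assumption is made on the limit shape.

\section{Introduction}

Open each edge of $\sZ^d$, $d\ge2$, independently with probability $p$. For $p>p_c$ there is a unique infinite open cluster $\mathcal C_p$. The chemical distance $D(x,y)$ is the least number of edges in an open path from $x$ to $y$. It is the passage time of first passage percolation \cite{HW} with law $p\delta_1+(1-p)\delta_\infty$. On $\mathcal C_p$ it is comparable to the Euclidean distance \cite{AP}, and at large scales it is given by a deterministic norm $\mu_p$, the time constant \cite{GM04}.

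The dependence of the time constant on the law was studied by Cox and Kesten \cite{CK} for finite passage times. Garet, Marchand, Procaccia and Th\'eret \cite{GMPT} proved that $p\mapsto\mu_p$ is continuous. Dembin \cite{Dem} obtained the modulus $|q-p|\,|\log|q-p||$, and Cerf and Dembin \cite{CD} removed the logarithm; see also \cite{CNN,DG}. These proofs bound the cost of bypassing the edges of a geodesic that become closed.

Differentiability requires this cost to have a single limiting value. A corner in $p\mapsto\mu_p$ would be a first order phase transition, at which two kinds of paths with different local structures are equally fast. Corners do occur when the parameter is an additive shift of weights with atoms \cite{SZ,KRS}. Bates \cite{Bates} showed that the empirical measure along a geodesic converges for a generic law, which gives no information on a prescribed one. Differentiability with respect to the \emph{direction} was recently obtained in some planar models \cite{OAI,JRS}. Let $\vec p_c$ be the threshold of oriented bond percolation on $\sZ^d$. We prove the following theorem.

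\begin{thm}[Differentiability of the time constant]\label{main}
Let $d\ge2$. The map $p\mapsto\mu_p(e_1)$ is of class $C^1$ on $(p_c,\vec p_c)$.
\end{thm}

Numerically, this interval is $(0.5,0.645)$ for $d=2$ and $(0.249,0.382)$ for $d=3$. For large $d$ it is close to $(1/(2d),1/d)$.

Let $\gamma_N$ be the geodesic between the boxes of radius $\log^2N$ centred at $0$ and $Ne_1$, with ties broken as in Section \ref{defs}. A \emph{local observable} assigns to each edge $e$ of $\gamma_N$ a bounded number $a(e)$. For some fixed $\rho$, this number is a translation invariant function of the states of the edges within distance $\rho$ of $e$, and of the unoriented subpath formed by $e$ and at most $\rho$ edges on each side.

\begin{thm}[Law of large numbers along geodesics]\label{lln}
Let $p\in(p_c,\vec p_c)$ and let $a$ be a local observable. There is a constant $\bar a(p)$ such that
$$\lim_{(p',N)\to(p,\infty)}\E_{p'}\Big|\frac1N\sum_{e\in\gamma_N}a(e)-\bar a(p)\Big|=0 .$$
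\end{thm}

The proof also shows that the limit shape has no flat piece at $e_1$.

\begin{cor}\label{exposed}
For $p\in(p_c,\vec p_c)$ and $y\notin\mathbb Re_1$, we have $\mu_p(y)>\mu_p(e_1)y_1$.
\end{cor}

To prove Theorem \ref{lln}, we take two independent long geodesics and insert the same random slab in both environments. If this slab contains an exceptionally fast path, both geodesics use a common piece of it, so their local statistics agree. This is a form of the Imry--Ma mechanism \cite{AW}, implemented by resampling as in \cite{vdBK}. The difficulty is that the gain must exceed the cost of reaching the fast path with a probability that does not vanish with the scale.

Section \ref{defs} collects the tools. In Section \ref{modif} we show that a geodesic can be shortened by a polynomial amount at a bounded cost in probability. Section \ref{tail} gives a substitute for Ehrhard's inequality \cite{Ehr} for the chemical distance. In Section \ref{renorm} we find scales at which gains and access costs have the same order. Section \ref{long} describes long geodesics at these scales, and Section \ref{final} contains the proofs of the main results.

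\begin{rk}
Other directions and parameters $p\ge\vec p_c$ are not treated. We use $p<\vec p_c$ through \eqref{jac}, and the symmetries fixing $e_1$ from Section \ref{renorm} on. Several ideas are borrowed. Section \ref{modif} is inspired by Tao's entropy decrement argument \cite{Tao}, and Section \ref{tail} by the martingale method of Newman and Piza \cite{NP}. Skeletons and convex hulls come from Alexander \cite{Alex}, and record scales from Basu, Sidoravicius and Sly \cite{BSS}.
\end{rk}

\section{Definitions and preliminary results}\label{defs}

We fix $p\in(p_c,\vec p_c)$. The constants $c,C$ depend on $d$ and $p$. We write $y=(y_1,y')$ for a vector, $|y|$ for its sup norm and $B(x,R)=\{z:|z-x|\le R\}$. An edge belongs to a set if both its endpoints do. Dyadic means equal to a power of two. At scale $r$, an event is \emph{negligible} if its probability is $O(r^{-k})$ for every $k$. The inequalities of Harris and BK are used freely \cite{Grim}.

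Put $\mu=\mu_p(e_1)$ and $f(y)=\mu_p(y)-\mu y_1$. By symmetry, $f$ is nonnegative, convex, homogeneous and nonincreasing in $y_1$, and
$$f(y_1e_1+|y'|e_2)\le f(y)\le f(y_1e_1+\|y'\|_1e_2).$$
Paths are self-avoiding. If $\pi$ has displacement $\vec\pi$, we set $t(\pi)=|\pi|-\mu\vec\pi_1$ and call $-t(\pi)$ its \emph{gain}. For $u,v\in\mathbb R^d$, let $D^*(u,v)$ be the chemical distance between the points of $\mathcal C_p$ closest to $u$ and $v$, and let $t^*(u,v)=D^*(u,v)-\mu(v-u)_1$. Then $t^*$ is subadditive, and $\E t^*(0,y)\ge f(y)$ for $y\in\sZ^d$.

Each edge carries an independent uniform label. Among the shortest open paths between two sets, the \emph{selected geodesic} is the one with the least sum of labels. Its subpaths are selected geodesics.

We use the following known results.
\begin{itemize}
\item Call $B(x,R)$ \emph{regular} if any two of its vertices whose clusters have diameter larger than $R$ are at chemical distance at most $\beta R$. This event depends only on $B(x,3\beta R)$. For a suitable $\beta\ge1$ it fails with probability at most $Ce^{-cR}$, uniformly for parameters near $p$ \cite[Theorem 4.1]{Dem}.
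\item The diameter of a finite cluster and the distance from $0$ to $\mathcal C_p$ have exponential tails. Together with \cite{AP}, the moderate deviations and the rate of convergence of \cite{GM10} give, for $|y|\le100r$ and $s\ge r^{0.55}$,
\begin{equation}\label{crude}
\Prb(|D^*(0,y)-\mu_p(y)|>s)\le Ce^{-cs/\sqrt r}.
\end{equation}
\item Let sites be marked independently with probability $\ep$. The largest number of marks in a connected set of $n$ sites containing $0$ has mean at most $Cn\ep^{1/d}$ \cite{Mar}. This extends to finitely dependent fields by splitting $\sZ^d$ into sublattices.
\item A \emph{hook} of a path is a translate of $(0,e_2,e_1+e_2,e_1)$ contained in it. Its \emph{key} is the corresponding translate of the edge $\langle0,e_1\rangle$. Since $p<\vec p_c$, Jacquet's pattern theorem \cite[Theorem 1.4]{Jac}, applied to a unit square with one closed side, gives
\begin{equation}\label{jac}
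\Prb(0\leftrightarrow x\text{ and some geodesic from $0$ to $x$ has no hook})\le Ce^{-c|x|}.
\end{equation}
\end{itemize}

\begin{lem}\label{hook}
Let $\gamma$ be a selected geodesic from $A$ to $B$. If $k$ of its keys are opened, the new selected geodesic is $\gamma$ with these hooks replaced by their keys. It is shorter by $2k$.
\end{lem}
\begin{proof}
Distinct hooks share no edge, as otherwise a vertex would have degree three in $\gamma$. So it suffices to open one key, with endpoints $u,v$ in the order of $\gamma$. A path that avoids it, or crosses it from $v$ to $u$, has length at least $|\gamma|$. The best path crossing it from $u$ to $v$ uses the selected geodesics from $A$ to $u$ and from $v$ to $B$.
\end{proof}

Given finite sets $A,B$ and a cutoff $n_*$, let $T=\min(D(A,B),n_*)$. When $T<n_*$ we say that the selected geodesic $\gamma$ \emph{exists}. The \emph{influence} $\nabla_e$ is the value of $T$ with $e$ closed minus its value with $e$ open.

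For $|y|\le100r$, the \emph{problem from $0$ to $y$ at scale $r$} is given by $A=B(0,\log^2r)$, $B=B(y,\log^2r)$ and $n_*=C_*r$, with $C_*$ large. We then write $T_y$ for $T$. Outside a negligible event, $|T_y-D^*(0,y)|\le C\log^2r$.

Let $R_e$ be the least dyadic $R$ such that $B(e,R)$ is regular when $e$ is closed. Let $R_1\ge\log^3r$ and $|y|\ge10R_1$. Outside a negligible event all relevant $R_e$ are at most $\log^2r$, and
\begin{equation}\label{infl}
\begin{aligned}
\nabla_e&\le CR_1&&\text{if $e$ is within distance $R_1$ of $\{0,y\}$,}\\
\nabla_e&\le\beta R_e\one\{e\in\gamma\text{ when $e$ is open}\}&&\text{otherwise.}
\end{aligned}
\end{equation}
Indeed, in the second case we reconnect the two halves of $\gamma$. In the first case we connect its long half to a vertex of $\mathcal C_p$ in the nearby box.

\section{Modification of a geodesic}\label{modif}

In this section the labels are frozen and the parameter is any number near $p$. Suppose that a slab $\{a\le z_i\le a+\ell\}$ separates $A$ from $B$, with $A$ in $\{z_i<a\}$. Let $x_j$ be the first vertex of $\gamma$ in $\{z_i=j\}$. We call $\gamma[x_a,x_{a+\ell}]$ the \emph{portion} of $\gamma$ associated with the slab. The part of $\gamma$ up to $x_j$ is determined by $x_j$ and the edges of $\{z_i\le j\}$. Let $\lambda_j(y)$ be the conditional probability, given these edges, that $\gamma$ exists and $x_j=y$. Put $\lambda_j=\lambda_j(x_j)$.

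\begin{defn}\label{adm}
A configuration is admissible if $\gamma$ exists and:
\begin{enumerate}
\item[(i)] the portion has at most $\ell^2$ edges;
\item[(ii)] each of its subpaths with endpoints at distance at least $\log^3\ell$ has a hook;
\item[(iii)] $\lambda_{a+\ell}\le e^{\ell^{1/4}}\lambda_a$.
\end{enumerate}
\end{defn}

At parameter $p$, if $n_*$ and the diameter of $A$ are at most $\ell^2$, the probability that $\gamma$ exists and the configuration is not admissible is at most $e^{-\log^2\ell}$ for large $\ell$. This follows from \eqref{jac} and from $\Prb(\lambda_a<s)\le\ell^Cs$.

\begin{prop}\label{soft}
There is $c_0>0$ such that the following holds for large $\ell$. Let $\cE$ be an event made of admissible configurations and let $1\le U\le\ell^{c_0}$. Let $\cE^U$ be the set of configurations obtained from those of $\cE$ by opening more than $U$ and at most $2U$ keys of the portion. Then
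$$\Prb(\cE^U)\ge c_0\Prb(\cE)-e^{-\log^2\ell}.$$
\end{prop}

\begin{proof}
We may assume that $z:=-\log\Prb(\cE)\le\log^2\ell$. Expectations are taken under $\nu=\Prb(\cdot\,|\,\cE)$.

\emph{Step 1: coordinates.} Choose $K$ with $\sqrt\ell/5<5^K\le\sqrt\ell$. Cut the slab into $n=n_05^K$ layers of width at least $3\log^3\ell$, with $n_0\ge\ell^{1/3}$. Let $\xi_0$ consist of $x_a$ and the states of the edges of $\{z_i\le a\}$. For $1\le k\le n$, let $\xi_k$ consist of the hitting point of the far side of the $k$-th layer and the states of the remaining edges up to that side. Let $\xi_{n+1}$ contain all other states.

Let $m$ be the product of the counting measures on the positions and the Bernoulli laws on the states. On the set where $\gamma$ exists and the positions are its hitting points, $m$ coincides with $\Prb$. Let $\rho_k$ be the density of the law of $(\xi_0,\dots,\xi_k)$ under $\nu$.

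By (i), once $\xi_0,\dots,\xi_j$ and all the states are fixed, at most $h=(2\ell^2+1)^d$ choices of the later positions give $\rho_k>0$. Hence $\E[\rho_j/\rho_k]\le h$ for $j\le k$. Moreover $\rho_n\le e^z\lambda_{a+\ell}$ and $\E[\lambda_a/\rho_0]\le1$, so (iii) gives $\E\log(\rho_n/\rho_0)\le z+\ell^{1/4}$.

A \emph{block} of level $k\le K$ is an interval $I=(j5^k,(j+1)5^k]\subset\{1,\dots,n\}$. If $k\ge1$ it has children $I_1<\dots<I_5$. Put
$$\Psi_I=\sum_{j\in I}\rho_j,\qquad G_I=\frac15\sum_{i=1}^5\E\log(\Psi_I/\Psi_{I_i})\ge0 .$$
For a block $I=(j_0,j_1]$ of level $K$ and $j\in I$, Jensen's inequality gives
$$\E\log(\Psi_I/\rho_j)\le\E\log(\rho_{j_1}/\rho_{j_0})+\log(5^Kh^2).$$
Telescope over the $n_0$ top blocks and over the levels. We find that the average of $G_I$, over a uniform level in $\{1,\dots,K\}$ and a uniform block of that level, is at most a constant $A_0=A_0(d)$.

\emph{Step 2: schemes.} A \emph{scheme} on $I$ is a random rule depending only on the coordinates up to the end of $I$. It opens $u\in[1,U]$ keys, whose hooks lie in distinct layers of $I$ and precede the hitting points of those layers. It outputs the new state $\xi'$ and a real \emph{price} $c$, subject to
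\begin{equation}\label{kraft}
\int\mathbf E_\xi\big[e^{-c}\varphi(\xi')\big]\,m(d\xi)\le\int\varphi\,dm\qquad\text{for all }\varphi\ge0 .
\end{equation}
The price may be infinite off the support of $\nu$. By Lemma \ref{hook}, a scheme does not change the positions. Schemes on disjoint blocks can be composed from right to left, and \eqref{kraft} then holds with the sum of the prices.

The \emph{value} of a scheme is $\E[M\log_2u-c]$, where $M$ is a constant fixed in Step 4. Let $\Phi_I$ be the supremum of the values. In one layer, by (ii), we can open a key within distance $\log^3\ell+1$ of the hitting point. An output then has at most $\log^C\ell$ preimages, so $\Phi_I\ge-C\log\log\ell$ at level $0$.

Take one scheme on each block of a given level. Composing the weighted kernels $\frac12(\mathrm{Id}+e^{-c_I}\times\text{scheme})$ gives $\E\prod_I\frac12(1+e^{-c_I})\le e^z$. There are at least $n_0\ge z$ blocks, so the average of $\E c_I^-$ is at most $2$. In particular the average of $\Phi_I$ at level $K$ is at most $M\log_2U+2$.

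A scheme on a child is a scheme on $I$, so $\Phi_I\ge\Phi_{I_i}$. Let $\eta=5\cdot10^{-5}$, and fix on every block a scheme whose value is within $\eta/2$ of the supremum. If $c_0$ is small, telescoping shows that the average of $\Phi_I-\frac15\sum_i\Phi_{I_i}$ is at most $\eta/40$. By Markov's inequality, there is a block $I$ such that $G_I\le4A_0$, the schemes of its children all have value at least $\Phi_I-\eta$, and their prices satisfy $\sum_i\E c_i^-\le40$.

\emph{Step 3: a bounded price.} Let $Q_i$ be the law of the output of the scheme on $I_i$, restricted to the coordinates up to the end of $I$. Let $q^i$ be its density. Fix $i\in\{2,3\}$ and put $\bar q=(q^i+q^5)/2$. Choose $j\in\{i,5\}$ uniformly, apply the scheme on $I_j$, and add $\log(\bar q/q^j)(\xi')$ to the price. Then \eqref{kraft} still holds. The value exceeds the average of the two values by the mean relative entropy of $Q_i$ and $Q_5$ with respect to their average. This entropy is therefore at most $\eta$, and Pinsker's inequality gives $d_{TV}(Q_i,Q_5)\le0.01$.

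Up to the end of $I_4$, the law $Q_5$ coincides with $\nu$. Now apply the schemes on $I_3$ and $I_2$ together, and call the output $\xi'$. Its law $Q$ is within $0.02$ of $\nu$ on these coordinates. Let $q_j$ be its marginal densities, and define a new price
$$c^*=\log\sum_{j\in I_4}q_j(\xi')-\log\Psi_{I_4}(\xi).$$
For $j\in I_4$ the composed rule sends $\rho_jm$ to $q_jm$. Hence $c^*$ satisfies \eqref{kraft}. Since $\Psi_{I_1}(\xi')=\Psi_{I_1}(\xi)$,
$$c^*=\log\frac{\sum_{j\in I_4}q_j}{\Psi_{I_4}}(\xi')+\log\frac{\Psi_{I_4}}{\Psi_{I_1}}(\xi')+\log\frac{\Psi_{I_1}}{\Psi_{I_4}}(\xi).$$
Let $F$ be the event that $q_j>2\rho_j$ for some $j\in I_4$. Decomposing on the first such $j$ gives $Q(F)\ge2\nu(F)$, whence $Q(F)\le0.04$. Also $\E|\log(\Psi_{I_1}/\Psi_{I_4})|\le20A_0$. So the last two terms exceed $1000A_0$ with probabilities at most $0.04$ and $0.02$. Thus $c^*\le C_0:=2000A_0+1$ with probability at least $0.9$.

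\emph{Step 4: doubling.} Let $H=\{c^*\le C_0,\ u_2+u_3\le U\}$. On $H$, output the combined modification with price $c^*+\log3$. Off $H$, output one of the two separate modifications, chosen uniformly, with its own price plus $\log3$. This is a scheme on $I$. Since $\log_2(u_2+u_3)\ge1+\frac12(\log_2u_2+\log_2u_3)$, its value is at least
$$\Phi_I-\eta-\log3-20+(M-C_0)\Prb(H).$$
With $M=C_0+220$ we get $\Prb(H)\le0.1$. So with probability at least $0.8$ we have $c^*\le C_0$ and $U<u_2+u_3\le2U$. By \eqref{kraft}, $0.8\le e^{C_0}\Prb(\cE^U)/\Prb(\cE)$.
\end{proof}

\section{Control of the lower tail}\label{tail}

\begin{prop}\label{ehr}
In the problem from $0$ to $y$ at scale $r$, for all $\lambda\in[0,1]$,
$$\log\E e^{-\lambda(T-\E T)}\ge c\lambda^2\big(\Var T-r^{o(1)}\big).$$
\end{prop}

\begin{proof}
We keep the labels frozen. Reveal the edges at independent uniform times $\tau_e\in[0,1]$. Let $\cF_s$ contain these times and the states revealed up to time $s$. Let $\mathcal K$ be the set of keys of $\gamma$, and put
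$$\kappa_e=\Prb(e\in\mathcal K\,|\,\cF_{\tau_e-}),\qquad V=\sum_e\E\kappa_e^2,\qquad\|X\|^2=\int_0^1\E\big[\E(X|\cF_s)^2\big]ds .$$
Open each closed edge $e$ with probability $\lambda'\kappa_e$. Since $\kappa_e$ is predictable, the chain rule and convexity show that the new law has relative entropy at most $C\lambda'^2V$. By Lemma \ref{hook}, the mean of $T$ decreases by at least $2\lambda'V$. The variational formula for entropy, with $\lambda'=c\lambda$, gives $\log\E e^{-\lambda(T-\E T)}\ge c\lambda^2V$. It remains to prove that $\Var T\le CV+r^{o(1)}$.

The martingale decomposition gives $\Var T=p(1-p)\sum_e\|\nabla_e\|^2$. Also $\sum_e\|\one_{e\in\mathcal K}\|^2\le CV$. Let $R_1=\exp(\log^{2/3}r)$. We may assume $|y|\ge10R_1$. By \eqref{infl}, the edges within distance $R_1$ of $\{0,y\}$ contribute $r^{o(1)}$. The sums below are over the other edges.

Let $Y_{e,R}$ be the indicator that, after all edges of $B(e,R)$ are opened, $\gamma$ exists and uses one of them. It does not depend on the states in the box, it increases with $R$, and it equals $1$ if the actual $\gamma$ uses an edge of the box. If an event $\cB$ depends only on the box, then
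\begin{equation}\label{factor}
\|\one_\cB Y_{e,R}\|^2\le\Prb(\cB)\|Y_{e,R}\|^2 .
\end{equation}
Put $\cY(R)=\sum_e\|Y_{e,R}\|^2$. By \eqref{infl} and \eqref{factor},
$$\Big(\sum_e\|\nabla_e\|^2\Big)^{1/2}\le1+C\sum_{R\le\log^2r,\ R\text{ dyadic}}Re^{-cR}\,\cY(3\beta R)^{1/2}.$$
So it suffices to show that $\cY(R)\le R^C(V+1)$ for large $R\le\log^3r$. We claim that for a constant $C_2$, and $\ell=R^{C_2}$ large and at most $\sqrt{R_1}$,
\begin{equation}\label{rec}
\cY(R)\le\ell^C\big(V+e^{-c\log^2\ell}\,\cY(C\ell)\big).
\end{equation}
Since $\cY\le r^C$, this gives the desired bound when $\log\ell\ge C\sqrt{\log r}$. Downward induction on $R$ then gives it in general.

Let us prove \eqref{rec}. Put $\bB=B(e,3\beta\ell)$. Let $\|\cdot\|_\bB$ be defined like $\|\cdot\|$, with the states in $\bB$ revealed at time $0$. The integrand of $\|X\|^2$ increases with $s$. For $s\ge1-1/|\bB|$, the whole of $\bB$ is revealed with probability at least $1/4$; here $|\bB|$ counts edges. Therefore $\|X\|^2\le\|X\|_\bB^2\le4|\bB|\,\|X\|^2$.

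We can write $\|X\|^2_\bB=\int_0^1\E[X(\omega^1)X(\omega^2)]ds$, for two configurations that share $\bB$ and the edges revealed by time $s$. Condition on both of them outside $\bB$. Let $T^k_{\rm out}$ be the value of $T$ in $\omega^k$ with $\bB$ closed. Let $Z$ be the indicator that $\gamma$ uses an edge of $\bB$.

Suppose that $Y_{e,R}(\omega^k)=1$ for $k=1,2$, and that $B(e,R)$ and $B(e,\ell)$ are regular. On the geodesic in the definition of $Y_{e,R}(\omega^k)$, let $v_k$ be the first vertex in $B(e,R)$. Let $u_k$ be the last earlier vertex at distance $\ell$ from $e$. Bypassing $B(e,R)$, we get in $\omega^k$
\begin{equation}\label{near}
D(A,u_k)+D(u_k,v_k)+D(v_k,B)\le T^k_{\rm out}+\beta R,\qquad D(u_k,v_k)\le\beta\ell .
\end{equation}
Fix $u_1,v_1,u_2,v_2$, for which there are at most $\ell^C$ choices. Then \eqref{near} is an increasing event of the states in $\bB$. Apply Proposition \ref{soft} to the geodesic from $u_1$ to $v_1$, and then to the one from $u_2$ to $v_2$, with slabs of width $\lfloor\ell/2\rfloor$ and $U=\beta R$. This is allowed if $C_2$ is large. After both modifications $T(\omega^k)<T^k_{\rm out}$, so $Z(\omega^1)=Z(\omega^2)=1$. Hence
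$$\Prb\big(Y_{e,R}(\omega^1)Y_{e,R}(\omega^2)=1\,|\,\text{outside}\big)\le\ell^C\Big(\Prb\big(Z(\omega^1)Z(\omega^2)=1\,|\,\text{outside}\big)+e^{-c\log^2\ell}\Big).$$
The left side vanishes unless $Y_{e,3\beta\ell}=1$ in both configurations. Thus
$$\|Y_{e,R}\|^2\le\ell^C\big(\|Z\|^2+e^{-c\log^2\ell}\|Y_{e,3\beta\ell}\|^2\big).$$
Finally, let $\cB$ be the event that some geodesic with $\ell$ edges starts in $\bB$ and has no hook. It depends only on $B(e,C\ell)$, and $\Prb(\cB)\le\ell^Ce^{-c\ell^{1/d}}$ by \eqref{jac}. We have
$$Z\le\sum_{e'\in B(e,C\ell)}\one_{e'\in\mathcal K}+\one_\cB Y_{e,C\ell}.$$
Using \eqref{factor} and summing over $e$, we obtain \eqref{rec}.
\end{proof}

\section{Renormalization}\label{renorm}

\subsection{Good scales}
For $w\ge1$, define the cell $\Cell(r,w)=[-r,r]\times[-w,w]^{d-1}$.

\begin{lem}\label{bk}
Let $\varphi\ge0$ be a translation invariant function on paths. Let $Z_\varphi$ be its supremum over the open paths starting in $\Cell(r,w)$, and suppose $\E e^{Z_\varphi}\le3$. There is a variable $S\ge0$ with $\Prb(S>s)\le e^{-s}$ and the following property. For every open path starting in $\Cell(r,w)$, cut into consecutive pieces $\pi_1,\dots,\pi_k$,
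$$\sum_i\varphi(\pi_i)\le C_1\sum_i\big(1+|(\vec\pi_i)_1|/r+|\vec\pi_i'|/w\big)+2S,$$
where $C_1\ge1$ depends only on $d$.
\end{lem}
\begin{proof}
Cover $\sZ^d$ by a grid of translates of the cell. Fix $k$, the cells containing the starting points, and the integers $n_i=\lfloor\varphi(\pi_i)\rfloor$. By BK, these data occur with probability at most $\prod_i3e^{-n_i}$. Give them the weight $\prod_i\exp(n_i/2-C(1+d_i))$, where $d_i$ is the grid distance between consecutive cells. For large $C$, the expected total weight of the data that occur is at most $1$. Let $S$ be the positive part of the logarithm of this total weight.
\end{proof}

Let $r$ be dyadic and $\mu\le W\le r^{2/3}$. Define $w=w(W,r)$ by $f(re_1+we_2)=W$, so that $W/\mu\le w\le2r$.

A \emph{step} is a path which, except possibly at its last vertex, stays at distance less than $r$ from its starting point in the first coordinate and less than $2w$ in the others. It is \emph{lateral} if $|\vec\pi'|\ge2w$. Put $g(\pi)=(W\one_{\rm lateral}-t(\pi))^+$. An \emph{access vector} is a vector $y$ with $r/2\le y_1\le r$ and $\|y'\|_1\le wy_1/(2r)$.

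Let $Z^-$ be the maximum of $g$ over the open steps starting in $\Cell(r,w)$. Let $Z^+$ be the supremum of $(t^*(u,u+y)-2W)^+$ over $u\in\Cell(r,w)$ and access vectors $y$. Fix $b=c_0/4$, $q=4d/b$ and $L=20C_1$.

\begin{defn}
The pair $(W,r)$ is good if $\E e^{LZ^-/W}\le2$ and $\|Z^+\|_{L^q}\le W$.
\end{defn}

Let $(W,r)$ be good and let $\pi$ be an open path starting in the cell. Cut $\pi$ into $k_0$ arbitrary parts, and cut each part greedily into steps. Let $m$ be the total number of steps. Lemma \ref{bk} gives
\begin{equation}\label{sk}
\sum_ig(\pi_i)\le W\Big(\frac m4+S\Big),\qquad t(\pi)\ge W\Big(\frac m4-\frac{\vec\pi_1}{2r}-k_0-S\Big).
\end{equation}
For the second bound, note that at least $(m-\vec\pi_1/r)/2$ steps do not advance by $r$. Apart from at most $k_0$ of them, these are lateral or go back by $r$, so they satisfy $t\ge W-g$. All other steps satisfy $t\ge-g$. Since $Z^-$ depends on finitely many edges, \eqref{sk} also holds for parameters close enough to $p$.

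Let $W(r)$ be the least dyadic $W$ such that $(W',r)$ is good for all dyadic $W'\in[W,r^{2/3}]$. Put $w(r)=w(W(r),r)$.

\begin{lem}\label{poly}
For large $r$, we have $r^{2b}\le W(r)\le2r^{0.6}$.
\end{lem}
\begin{proof}
Lateral steps have $f(\vec\pi)\ge W$ and access vectors have $f(y)\le W$. So \eqref{crude}, the bound on finite clusters and a union bound give the upper bound.

Suppose that $(W,r)$ is good with $r^{2b}\le W\le2r^{2b}$. Then $T_{re_1}\le\mu r+4W$ with probability at least $1/2$. Apply Proposition \ref{soft} to the slab $[r/4,3r/4]$ with $U=(r/2)^{c_0}$. We get $T_{re_1}\le\mu r+4W-2U$ with probability at least $c_0/4$. But $T_{re_1}\ge\mu r-W(3+S)$ by \eqref{sk}, and $U/W\to\infty$. This is a contradiction.
\end{proof}

\subsection{Record scales}
We call $r$ a \emph{record} if $W(r)r^{-b}$ is at least as large as at all smaller dyadic scales, starting from a fixed large one. By Lemma \ref{poly} there are infinitely many records.

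Let $r$ be a record, $W\in\{W(r)/2,W(r)\}$ and $w=w(W,r)$. For a small dyadic $\theta$, let $W_\theta$ be the least dyadic number above $\theta^bW(r)$, and let $w_\theta=w(W_\theta,\theta r)$. For large $r$ the pair $(W_\theta,\theta r)$ is good; we call it \emph{scale $\theta$}. The properties of $f$ give $\theta w\le w_\theta\le4\theta^bw$.

\begin{lem}\label{ui}
Fix $H\ge1$. The following estimates hold uniformly over large records.
\begin{enumerate}
\item[(a)] Let $J_\theta$ be the supremum of $t^*(u,u+y)^+$ over $u\in\Cell(Hr,Hw)$ and access vectors $y$ of scale $\theta$. Then $\|J_\theta\|_{L^q}\le C_H\theta^{b/2}W$.
\item[(b)] Let $\Gamma$ be the largest gain of an open path starting in $\Cell(Hr,Hw)$ with $\vec\pi_1\le Hr$. Then $\E e^{z\Gamma/W}\le C(z,H)$ for every $z$. The probability that such a path has gain at least $W$ and at most $\theta r$ edges tends to $0$ with $\theta$.
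\item[(c)] The variables $(Z^+/W)^q$ are uniformly integrable.
\end{enumerate}
\end{lem}
\begin{proof}
The region is covered by $C_H\theta^{-d}$ cells of scale $\theta$. This gives (a). It also gives (b), by \eqref{sk} at scale $\theta$, with $\theta$ small in terms of $z$.

For (c), split an access vector into at most $2/\theta$ collinear access vectors of scale $\theta$. Thus $Z^+\le\sum_iM_i$, where $M_i$ is $J_\theta$ restricted to starting points in the $i$-th slab of width $\theta r/2$. Outside a negligible event, $M_i$ is determined by the edges within distance $C\theta r$ of this slab. Apply Rosenthal's inequality to $\sum_iM_i\one_{M_i>W}$, after splitting the sum into boundedly many independent families. We get
$$\E\big[((Z^+-CW/\theta)^+)^q\big]\le C\theta^{-1+qb/2}W^q .$$
The factor in front of $W^q$ tends to $0$ with $\theta$.
\end{proof}

\begin{prop}\label{gain}
For every $z$ there is $c(z)>0$ such that, for every large record $r$, some $y\in\Cell(4r,8w(r))$ satisfies
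$$\Prb\big(T_y\le\mu y_1-zW(r)\big)\ge c(z).$$
\end{prop}

\begin{proof}
Let $W=W(r)/2$, $w=w(W,r)$ and $\alpha(y)=\E t^*(0,y)$. The pair $(W,r)$ is not good. We claim that
\begin{equation}\label{var}
\Var t^*(0,y)\ge c(\alpha(y)+W)^2\quad\text{for some }y\in\Cell(4r,8w).
\end{equation}
Assume this for now, and take $\lambda=z/W$ in Proposition \ref{ehr}. For large $z$ we get $\E e^{-\lambda(T_y-\mu y_1)}\ge e^{cz^2}$. By Lemma \ref{ui}(b), the second moment of this exponential is at most $C(z)$. The Paley--Zygmund inequality gives the proposition.

Suppose that \eqref{var} fails, so that the ratio of its two sides tends to $0$ uniformly along a sequence of records. We show that $(W,r)$ is eventually good. Consider the net $\frac{\theta r}4\sZ\times\frac{w_\theta}{8d}\sZ^{d-1}$. It has $O(\theta^{-d})$ points in $\Cell(4r,8w)$. Every point is preceded and followed by a net point at an access vector of scale $\theta$. Let $\theta\to0$ slowly along the sequence. With probability tending to $1$, we have $J_\theta=o(W)$, and
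$$t^*(u,v)=(1+o(1))\alpha(v-u)+o(W)$$
for all relevant pairs of net points. Define
$$\bar\alpha(x)=\min\big(3W,\ \inf\{\alpha(y):y\in x+\Cell(2\theta r,w_\theta)\}\big).$$
Extend a path at both ends to net points. With probability tending to $1$, every open path $\pi$ starting in $\Cell(r,w)$ with $\vec\pi\in\Cell(r,3w)$ satisfies
\begin{equation}\label{unif}
t(\pi)\ge\bar\alpha(\vec\pi)-o(W).
\end{equation}
Paths in finite clusters are polylogarithmically short and satisfy this trivially. Since $\alpha\ge f-C$, we have $\bar\alpha\ge-C$, and $\bar\alpha(\vec\pi)\ge W$ for lateral steps. So $Z^-/W\to0$ in probability. Lemma \ref{ui}(b) then gives $\E e^{LZ^-/W}\to1$.

We turn to $Z^+$. Fix a small dyadic $\theta_1$ and put $\ep=\theta_1^2$. For steps of scale $\theta_1$, let
$$\varphi(\pi)=(\bar\alpha(\vec\pi)-t(\pi)-\ep W)^+/(\ep W),$$
and let $\varphi=0$ on other paths. By \eqref{unif} and Lemma \ref{ui}(b), we have $\E e^{Z_\varphi}\to1$.

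Let $x$ satisfy $r/4\le x_1\le r$ and $\|x'\|_1\le wx_1/r$, so that $f(x)\le W$. Take a geodesic realizing $D^*(0,kx)$ with $k\to\infty$. By \eqref{sk} it has at most $Ck/\theta_1$ steps of scale $\theta_1$. By Lemma \ref{bk}, their values of $\bar\alpha$ sum to at most $k(1+C\theta_1)W$. Carath\'eodory's theorem gives $d+2$ displacements $v_i$ of such steps and coefficients $s_i\ge0$ with
$$\sum_is_iv_i=x,\qquad\sum_is_i\le C/\theta_1,\qquad\sum_is_i\bar\alpha(v_i)\le(1+C\theta_1)W .$$
Replace each $s_i$ by its integer part; this removes the terms with $\bar\alpha(v_i)=3W$. Replace each remaining $v_i$ by a nearby vector almost attaining the infimum in $\bar\alpha(v_i)$. By subadditivity we get $\hat x$ with $\alpha(\hat x)\le(1+C\theta_1+o(1))W$ and $x-\hat x\in\Cell(C\theta_1r,Cw_{\theta_1})$.

For a large constant $C'$, the vector $x-\hat x+C'\theta_1re_1$ is a sum of boundedly many access vectors of scale $\theta_1$. Hence $\alpha(x+C'\theta_1re_1)\le(1+C\theta_1^b+o(1))W$. If $\theta_1$ is small, this gives $\alpha(y)\le3W/2$ whenever $r/3\le y_1\le r$ and $\|y'\|_1\le3wy_1/(4r)$.

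Now join the two ends of any pair in the definition of $Z^+$ through two net points. We find that $Z^+=0$ with probability tending to $1$. By Lemma \ref{ui}(c), $\|Z^+\|_{L^q}=o(W)$. So $(W,r)$ is good, a contradiction.
\end{proof}

\begin{cor}\label{records}
The following hold for large records $r$.
\begin{enumerate}
\item[(a)] For all integers $\rho\in[20r,30r]$, $\Prb(t^*(0,\rho e_1)\le-W(r))\ge c$.
\item[(b)] $W(r)\le CW(r/2)$. For each $z$ and each large fixed dyadic $k$, $kW(r/k)\ge zW(r)$.
\end{enumerate}
Moreover, there are records $r_n\to\infty$ and a set $\cJ\subset\sZ$, unbounded in both directions, such that $2^jr_n$ is a record for each $j\in\cJ$ and all large $n$.
\end{cor}
\begin{proof}
For (a), concatenate a path given by Proposition \ref{gain} with $z$ large, a path with the reflected displacement, and a path along the axis. The last one has $t\le CW(r)$ with probability at least $1/2$. The three events concern distances between boxes of radius $\log^2r$, so they are increasing and Harris's inequality applies. Outside a negligible event the paths can be joined at polylogarithmic cost.

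For (b), \eqref{sk} at scale $r/k$ gives $c(z)\le\Prb(S\ge zW(r)/W(r/k)-2k-3)$. Take $k=2$ for the first assertion. If $kW(r/k)\le zW(r)/6$, we get $c(z)\le e^{3-4k}$, which is false for large $k$.

By (b), the running maximum of $\log_2(W(2^k)2^{-bk})$ has bounded increments. By Lemma \ref{poly} it grows linearly. So the exponents $k$ of the records have positive lower density. For fixed $i$, those with no other record in $[k+i,k+j]$, or none in $[k-j,k-i]$, have upper density tending to $0$ as $j\to\infty$. A diagonal extraction gives $r_n$ and $\cJ$.
\end{proof}

The bounded increments also show that $W(mr)\le m^CW(r)$ when $r$ and $mr$ are records.

\section{Probabilistic estimates on long geodesics}\label{long}

From now on, $\gamma$ is the geodesic of the problem from $0$ to $Ne_1$ at scale $N$, with parameter $p'$. The words \emph{in the limit} refer to upper limits as $(p',N)\to(p,\infty)$, with all other scales fixed. By monotonicity and the continuity of $\mu_p$, we have $t(\gamma)/N\to0$ in $L^1$.

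For dyadic $R$, choose uniformly a slab $J=\{a\le z_1\le a+R\}$, $a\in R\sZ$, among those separating $A$ from $B$. Let $\pi_J=\gamma[x_a,x_{a+R}]$ be its portion. Probabilities include the choice of $J$. Let $\Xi_J$ be the maximum of $|t|$ over the subpaths of $\pi_J$, and $d_J$ the diameter of $\pi_J$ in the last $d-1$ coordinates.

\begin{lem}\label{portions}
For large $R$, in the limit,
$$\E t(\pi_J)\le0,\qquad\E\Xi_J\le CW(R),\qquad\E d_J\le Cw(R).$$
The probability that $\gamma$ returns to $J$ after $x_{a+2R}$ is at most $CW(R)/R$. The two end pieces of $\gamma$ have mean length at most $CNW(R)/R$.
\end{lem}
\begin{proof}
The end pieces have gain $o(N)$, which gives the first bound. Cut $\gamma$ at the points $x_a$ and at the ends of the subpath of largest gain $\Gamma_J$ in each portion. By \eqref{sk}, there are at most $CN/R$ steps, both in mean and with probability tending to $1$. Moreover $\sum_J\Gamma_J\le\sum_ig(\pi_i)$, which has mean at most $CW(R)N/R$. The step count bounds $\E d_J$.

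As $t(\gamma)=o(N)$, the positive parts of $t$ on the portions and on the end pieces obey the same bound as the gains. We conclude using $\Xi_J\le|t(\pi_J)|+2\Gamma_J$. Finally, a portion that backtracks by $s$ has $\Xi\ge s$, so it causes a return to at most $\Xi/R$ slabs.
\end{proof}

\begin{lem}\label{peierls}
Partition each hyperplane $\{z_1=a\}$ into cubes of side $w(R)$. To each cube attach an event of probability at most $\ep$ at parameter $p$, depending only on the edges within distance $HR$ of the cube. It may also involve an independent copy of these edges. In the limit, the event attached to the cube containing $x_a$ has probability at most $C_H/\log(1/\ep)$.
\end{lem}
\begin{proof}
By the bound on the number of steps, with probability tending to $1$ the sequence of cubes belongs to a deterministic family of size $e^{CN/R}$. For a fixed sequence, a proportion $s$ of the events occur with probability at most $2^{N/R}(2\ep)^{c_HsN/R}$. A union bound concludes.
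\end{proof}

The \emph{gap} of $J$ is the length of the shortest open path from $A$ to $B$ avoiding the vertices of $\pi_J$, minus $|\gamma|$.

\begin{lem}\label{gap}
For slabs of width $\ell$, the probability that the gap is at most $\ell^{c_0/2}$ is, in the limit, a quantity tending to $0$ as $\ell\to\infty$.
\end{lem}
\begin{proof}
We first check that most portions are admissible. By Lemma \ref{portions}, most have at most $2\mu\ell$ edges. Condition (ii) then follows from \eqref{jac} and Lemma \ref{peierls}. For (iii), summing over the values of $x_a$ and $x_{a+\ell}$ gives
$$\E\big[(\lambda_a/\lambda_{a+\ell})(1+|x_{a+\ell}-x_a|)^{-2d}\big]\le C .$$
So the negative part of $\log(\lambda_{a+\ell}/\lambda_a)$ has average at most $C\log\ell$. The means of these logarithms telescope to at most $C\log N$. Thus the positive part also has average at most $C\log\ell$ in the limit, and Markov's inequality gives (iii).

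Fix $J$ and put $h=\ell^{c_0/2}$. Let $\cE$ be the event that the configuration is admissible and the gap is at most $h$. On $\cE^U$ the gap lies in $(2U,4U+h]$. Indeed, a path avoiding the new portion uses no opened key, and the new portion has no new vertex. For $U=4^ih\le\ell^{c_0}$ these intervals are disjoint. Proposition \ref{soft} gives $\Prb(\cE)\le C/\log\ell$.
\end{proof}

The next proposition will allow us to steer a geodesic at small cost. Let $\sigma(r)=w(r)/r$. Passing to a subsequence, we assume that $s_j=\lim_n\sigma(2^jr_n)/\sigma(r_n)$ exists in $[0,\infty]$ for each $j\in\cJ$.

\begin{prop}\label{slopes}
We have $\liminf_{j\to\infty,\,j\in\cJ}s_j=0$.
\end{prop}

\begin{proof}
Suppose that $s_j>\eta>0$ for all large $j\in\cJ$. We take $p'=p$ and $r=2^jr_n$, and write $W=W(r)$, $w=w(r)$. Fix $\ep>0$. We will choose constants $c_\ep$, $k$, $H$, $\theta$, $\zeta$ in this order, then $j$, then $n$.

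\emph{Step 1: many portions are cheap.} For paths with $\vec\pi_1=r$, let $\varphi(\pi)=(-t(\pi)-H_\ep W)^+/(\ep W)$, and let $\varphi=0$ otherwise. By Lemma \ref{ui}(b), $\E e^{Z_\varphi}\le3$ for a large constant $H_\ep$. Lemmas \ref{bk} and \ref{portions} give $\E(-t(\pi_J)-H_\ep W)^+\le C\ep W$ for slabs of width $r$. Since $\E t(\pi_J)\le0$ in the limit, a proportion $c_\ep>0$ of the portions have $t\le2C\ep W$. We call them \emph{cheap}. Fix a dyadic $k\ge32d/c_\ep$.

\emph{Step 2: most portions are straight.} To each portion of width $r_n$ associate the vector $(\vec\pi_J',d_J)/w(r_n)$. Its mean norm is at most $C$. Let $Y_i$ be the average of these vectors over the slab of width $2^ir_n$ containing a uniform point. This is a reverse martingale. So $\E\sqrt{1+|Y_i|^2}$ is bounded and nonincreasing in $i$. Take limits in $N$ and then in $n$ along subsequences. The resulting sequence converges as $i\to\infty$. By strict convexity, $Y_{j-i}-Y_{j+\log_2k}$ tends to $0$ in probability as $j\to\infty$, for each fixed $i$.

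Choose $H$ so that $|Y_{j+\log_2k}|\le H$ with probability at least $1-c_\ep/10$. Given $\zeta$, take $i$ large and then $j$ large. Outside probability $c_\ep/4$, a portion of width $kr$ then stays within transversal distance $\zeta w$ of a line of slope at most $Hw/(\eta r)$, and it backtracks by less than $\zeta r/H$. Indeed, its $k2^i$ subportions have almost the same slope, and each has transversal diameter at most $2H\sigma(r_n)r2^{-i}$. Backtracking is controlled by Lemma \ref{portions}.

\emph{Step 3: thin tubes are often crossed.} Given a line with such a slope, consider the event that an open path with $t\le2C\ep W$ goes from $\{z_1=0\}$ to $\{z_1=r\}$, stays in $\{-r/2\le z_1\le r\}$, and stays within $3\zeta w$ of the line. We claim that for small $\zeta$, some line gives this event probability at least $\sqrt\zeta$.

Suppose not. From a given cube, consider the lines with origin on a grid of mesh $\zeta w$ and slope on a grid of mesh $\zeta w/(kr)$. There are $C(k,H,\eta)\zeta^{-2(d-1)}$ of them. Along one line, the events in alternate slabs are independent. So the probability that, for one of these lines, $c_\ep k/2$ of the $k$ events occur is at most $C(k,H,\eta)\zeta^{-2d+c_\ep k/8}$. This tends to $0$ with $\zeta$. By Steps 1 and 2, this event occurs at $x_a$ for a proportion at least $c_\ep/4$ of the portions of width $kr$. This contradicts Lemma \ref{peierls}.

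\emph{Step 4: conclusion.} Choose $\theta$ so that $J_\theta\le\ep W$ with probability at least $1-\ep$, in a region large enough for the slopes above. There are at least $c\theta/\zeta$ disjoint translates of the tube of Step 3 within transversal distance $\theta w/(16d)$ of a given one. For small $\zeta$, one of them is crossed with probability at least $1-\ep$. We enter and leave it by access vectors of scale $\theta$.

Use such a crossing twenty times, alternating the slope with its opposite. With $\rho=20(1+2\theta)r$, we obtain $t^*(0,\rho e_1)\le C\ep W$ with probability at least $1-C\ep$. Also $\|t^*(0,\rho e_1)^+\|_{L^2}\le CW$. By Corollary \ref{records}(a),
$$\E t^*(0,\rho e_1)\le(C\sqrt\ep-c)W .$$
For small $\ep$ this contradicts $\E t^*(0,\rho e_1)\ge0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exposed}]
If $f(y)=0$ with $y'\ne0$, then $f(e_1+ve_2)=0$ for some $v>0$. Then $v\le\sigma(r)\le2$ for all $r$, which contradicts Proposition \ref{slopes}.
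\end{proof}

\section{Regularity of the time constant}\label{final}

\begin{proof}[Proof of Theorem \ref{lln}]
Assume $|a|\le1$ and fix a small $\delta>0$. We compare two independent problems, with parameters $(p_1,N_1)$ and $(p_2,N_2)$ close to $(p,\infty)$. Let $r=r_n$, $W=W(r)$, $w=w(r)$ and $R=mr$ with $\log_2m\in\cJ$. None of the constants chosen below depends on $n$, which is large.

\emph{Step 1: resampling a slab.} In one problem, let $J$ be a uniform slab of width $R$. Let $u=x_a$ and let $v$ be the last vertex of $\gamma$ in $J$. Translate so that $u=0$. By Lemma \ref{portions}, with probability at least $1-\delta$,
$$t(\gamma[u,v])\ge-CW(R)/\delta,\qquad\|v'\|_1\le Cw(R)/\delta .$$
By Proposition \ref{slopes}, we can fix a large $m$ such that the last bound is at most $\sigma(r)R/100$. Recall that $W(R)\le m^CW$.

Let $\wt\omega$ be $\omega$ with the states and labels in $J$ resampled. Given $J$, the pair $(\omega,\wt\omega)$ is exchangeable. Quantities computed in $\wt\omega$ carry a tilde. Define
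$$\bB=[R/2,R/2+r]\times[-w,w]^{d-1},\qquad T^\circ=|\gamma[A,u]|+\mu R+|\gamma[v,B]| .$$
Write $B_\alpha=B(\alpha,\log^2r)$. Let $\cM$ be the event that $\wt D(u,v)\le\mu R+HW$ and that, for all $\alpha\in\bB$,
$$\wt D(u,B_\alpha)\le\mu\alpha_1+HW,\qquad\wt D(B_\alpha,v)\le\mu(R-\alpha_1)+HW .$$
Each of these displacements is a sum of $O(m)$ access vectors. The vertices $u$ and $v$ lie on long open paths of $\wt\omega$. Apply Lemma \ref{peierls} to the event that the inequalities fail for some such $u$ in a given cube and some such $v$ with the above transversal bound. By goodness of $(W,r)$, this event has small probability for large $H$. So we can fix $H=H(m,\delta)\ge1$ such that $\cM$ holds and $T\ge T^\circ-HW$, with probability at least $1-C\delta$.

In that case $\wt T\le T+2HW$. By exchangeability, $\wt T\ge T-2HW\ge T^\circ-3HW$ with probability at least $1-C\delta$. Outside a negligible event all the boxes $B_\alpha$ are regular. Extending a path from $A$ to $\alpha$ through $v$, we then get
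$$\wt D(A,\alpha)\ge|\gamma[A,u]|+\mu\alpha_1-5HW,$$
and symmetrically on the other side. Hence the event
$$\cL=\Big\{\wt T\ge T^\circ-10HW,\ \ \forall\alpha,\alpha'\in\bB\ \ \wt D(A,\alpha)+\wt D(\alpha',B)\ge T^\circ-\mu(\alpha'-\alpha)_1-10HW\Big\}$$
has probability at least $1-C\delta$. As functions of the resampled states, $\cM$ is increasing and $\cL$ is decreasing.

\emph{Step 2: the two geodesics share a long piece.} Do this in both problems. After the translations, use the same resampled environment, with parameter $p$, in the box $B(\frac R2e_1,\frac R4)$. This changes the law of each problem by $o(1)$ in total variation.

Let $\cO$ contain all the randomness except the common states in $\bB$. Call $\cO$ \emph{typical} if $T_i\ge T_i^\circ-HW$, the events $\cM_i$ and $\cL_i$ have conditional probability at least $0.99$ for $i=1,2$, and the conditional probability that some $B_\alpha$ is not regular is at most $1/r$. This has probability at least $1-C\delta$. Fix a typical $\cO$ and let
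$$\cA=\{\wt T_1\le T_1^\circ-30HW\}.$$

We claim that $\Prb(\cA|\cO)\ge c_1$ for a constant $c_1>0$. Let $r'=2^jr$, with $j\in\cJ$ very negative. By Corollary \ref{records}(a) and \eqref{sk}, with probability at least $c$ there is an open path between small boxes around $0$ and $20r'e_1$ which has gain at least $W(r')/2$ and stays in $\Cell(Cr',Cw(r'))$. Place about $r/(40r')$ such paths in a row along the axis of $\bB$. They fit in $\bB$, and by Corollary \ref{records}(b) their total gain exceeds $40HW$. Harris's inequality with $\cM_1$, and the regularity of the boxes $B_\alpha$, prove the claim.

On $\cA$, the geodesic $\wt\gamma_1$ meets $\bB$, since $\cL_1$ holds for some states in $\bB$. Its parts before its first vertex and after its last vertex in $\bB$ use no edge of $\bB$. So they satisfy the bound in $\cL_1$, and the part in between has gain at least $20HW$. This part has at most $\mu r$ edges, so it lies in the common box. On $\cA\cap\cM_2$, with regular boxes, it can be used in the second problem. This gives $\wt T_2\le T_2^\circ-17HW$.

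Let $\alpha$ and $\alpha'$ be the first and last vertices of $\wt\gamma_2$ that belong to $\wt\gamma_1\cap\bB$. Suppose that there are none, or that $\wt\gamma_2[\alpha,\alpha']$ has gain less than $W$. Then the rest of $\wt\gamma_2$ witnesses $\cL_2^c$, and it uses no edge of $\wt\gamma_1$ in $\bB$. So $\cA$ and $\cL_2^c$ occur disjointly. By BK this has conditional probability at most $0.01\Prb(\cA|\cO)$. By Harris, $\Prb(\cA\cap\cM_2|\cO)\ge0.99\Prb(\cA|\cO)$.

Thus, with conditional probability at least $c_1/2$, the event $\cA$ holds, $\wt T_2\le T_2^\circ$, and $\wt\gamma_2[\alpha,\alpha']$ has gain at least $W$. This path then lies in the common box, and so does the subpath of $\wt\gamma_1$ between $\alpha$ and $\alpha'$. Both are selected geodesics, so they coincide. By Lemma \ref{ui}(b), we can fix $\theta$ so that this common piece has at least $\theta r$ edges, outside an event of unconditional probability $c_1\delta$.

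\emph{Step 3: homogeneity.} Let $\ell$ be the least dyadic number with $\ell^{c_0/2}\ge R^2$. Let $X$ be the average of $a$ over the $\ell^2$ edges of $\gamma$ preceding $u$. Call $(\omega,J)$ \emph{homogeneous} if $\gamma[u,v]$ has at most $H'R$ edges, and each of its subpaths with at least $\theta r$ edges has an average of $a$ within $\delta$ of $X$. The first condition fails with probability at most $c_1\delta/2$ for a large constant $H'$.

For the second, consider the averages of $a$ over dyadic blocks of consecutive edges of $\gamma$, around a uniformly chosen edge. They form a bounded reverse martingale. Fix $k$ values of $n$ so that the ranges of block lengths $[\delta\theta r/100,\ell^3]$ are disjoint. For one of these values, in both problems, the averages at the two ends of the range differ by $O(k^{-1/2})$ in $L^2$.

Only boundedly many of the short blocks meet the $H'R$ edges following $u$. Up to a small error, $X$ is an average of short blocks lying in the same long block as these. Each slab accounts for at least $R$ of the at most $C_*N$ edges of $\gamma$, so the estimate transfers from a uniform edge to a uniform slab. Hence, for large $k$ and this value of $n$, each problem is homogeneous with probability at least $1-c_1\delta$. The same holds for $(\wt\omega,J)$, which has the same law.

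If both resampled problems are homogeneous and share a piece with $\theta r$ edges, then $|\wt X_1-\wt X_2|\le3\delta$, since $a$ is local.

\emph{Step 4: resampling barely changes $X$.} Consider the slab of width $\ell$ lying two slabs to the left of the one containing $J$. Add three conditions on $\omega$ to the definition of a typical $\cO$:
\begin{itemize}
\item this slab has gap larger than $R^2$;
\item $\gamma$ uses at most $C\ell$ edges from its first visit to this slab until $u$;
\item the box $B(u,4H'R)$ is regular.
\end{itemize}
By Lemmas \ref{portions}, \ref{peierls} and \ref{gap}, they hold with probability at least $1-\delta$.

Suppose that the event of Step 2 occurs and that $\wt\omega$ is homogeneous. The first and last vertices of $\wt\gamma$ in $J$ then lie in $B(u,4H'R)$. Joining them in $\omega$ gives an $\omega$-open path from $A$ to $B$ of length at most $\wt T+O(R)\le T+O(R)$. By the gap condition, it meets the portion of $\gamma$ in the left slab at some vertex $y$. This vertex lies on the part of $\wt\gamma$ before $J$.

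Both $\gamma[A,y]$ and $\wt\gamma[A,y]$ are selected geodesics lying where $\omega=\wt\omega$. So they coincide. From $y$, both $\gamma$ and $\wt\gamma$ reach $J$ in $O(\ell)$ edges. Therefore $|X-\wt X|=O(1/\ell)$.

\emph{Step 5: conclusion.} The variables $X_1$ and $X_2$ are $\cO$-measurable. Steps 2 to 4 give
$$\frac{c_1}2\,\Prb(\cO\text{ typical},\ |X_1-X_2|>4\delta)\le Cc_1\delta .$$
Thus $\E|X_1-X_2|\le C\delta$. By Lemma \ref{portions}, the lengths of the portions differ from $\mu R$ by $O(W(R))=o(R)$ on average. So $N^{-1}\sum_{e\in\gamma}a(e)$ is within $\delta$, in $L^1$, of $\mu$ times the average of $X$ over the slabs. The normalized sums of the two independent problems therefore differ by at most $C\delta$ in $L^1$. As $\delta$ is arbitrary, they converge in $L^1$ to a constant.
\end{proof}

It remains to replace the influences by a local observable.

\begin{lem}\label{local}
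For every $\delta>0$ there is a local observable $a$ such that, in the limit,
$$\frac1N\E\sum_{e\in\gamma}|\nabla_e-a(e)|\le\delta .$$
\end{lem}
\begin{proof}
Apply the lattice animal bound of Section \ref{defs} to boxes of side $R$. The mean number of edges of $\gamma$ with $R_e>R$ is at most $NR^Ce^{-cR}$, for large dyadic $R\le\log^2N$. With \eqref{infl}, we can fix $h$ such that $\E\sum_{e\in\gamma}\nabla_e\one_{\nabla_e>h}\le\delta N/2$.

Let $\ell>h$ be dyadic. Let $\pi_e$ be the subpath formed by $e$ and $\lceil6\mu\ell\rceil$ edges on each side. Let $a(e)$ be the minimum of $h$ and the increase of the distance between the ends of $\pi_e$ when $e$ is closed. Set $a(e)=0$ if $e$ is too close to an end of $\gamma$. This is a local observable, and $\min(\nabla_e,h)\le a(e)$ away from the ends.

Suppose that $e$ lies in a portion of width $\ell$ whose two neighbours have gap larger than $h$, and that these three portions have at most $2\mu\ell$ edges each. If $\nabla_e\le h$, a shortest path avoiding $e$ meets both neighbouring portions. It meets the left one first, because it is within $h<\ell$ of being a geodesic. Its part between these two meetings is a bypass of $e$ with ends on $\pi_e$ and excess at most $\nabla_e$. So $a(e)=\min(\nabla_e,h)$.

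By Lemmas \ref{portions} and \ref{gap}, the mean number of other edges is at most $\delta N/(2h)$ when $\ell$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $F_N(p')=\E_{p'}[T_{Ne_1}]/N$. This polynomial converges to $\mu_{p'}(e_1)$ for $p'$ near $p$. By Russo's formula,
$$F_N'(p')=-\frac1{p'N}\,\E_{p'}\sum_{e\in\gamma}\nabla_e .$$
By Lemma \ref{local} and Theorem \ref{lln}, $F_N'(p')$ converges to a limit $\mathfrak d(p)$ as $(p',N)\to(p,\infty)$. Integrating between $p_1$ and $p_2$ and letting $N\to\infty$, we obtain
$$\lim_{\substack{p_1,p_2\to p\\p_1\ne p_2}}\frac{\mu_{p_2}(e_1)-\mu_{p_1}(e_1)}{p_2-p_1}=\mathfrak d(p).$$
This holds at every $p\in(p_c,\vec p_c)$. Taking $p_1=p$ shows that $\mathfrak d(p)$ is the derivative. Letting first $p_2\to p_1$ shows that the derivative is continuous.
\end{proof}

\end{document}
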